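\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\CC}{\mathcal C}\newcommand{\GG}{\mathcal G}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}\newcommand{\XX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}\newcommand{\sg}{\mathsf g}
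\newcommand{\bg}{\boldsymbol\gamma}\newcommand{\bx}{\boldsymbol\xi}\newcommand{\bb}{\mathbf b}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Cl}{\mathrm{Cl}_K^+}\newcommand{\Nm}{\mathrm N}

\title[Geodesic periods for individual fields]{Non-vanishing of geodesic periods for individual real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the periods of a Hecke--Maa{\ss} cusp form along the closed geodesics of a single real quadratic field of discriminant $D$ are almost all non-zero, and are normally distributed, when the regulator is at most $D^{o(1/\log\log D)}$ and parity does not force them to vanish. This removes the average over discriminants from a theorem of Constantinescu--Nordentoft and answers a question of Michel in this range. The proof needs small split primes. The recently announced zero-free half-plane for Dirichlet $L$-functions supplies them for all large $D$, and the large sieve does so for all but $O(X^\varepsilon)$ discriminants up to $X$. The main ingredient is a multiple mixing theorem, which we derive from expansion in $\SL_2(\Z/N\Z)^k$.
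\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a real quadratic field of discriminant $D$, with narrow class group $\Cl$ of order $h$ and fundamental totally positive unit $\epsilon_D$. Each $A\in\Cl$ determines a closed geodesic $\CC_A$ on the modular surface, of length $\ell=2\log\epsilon_D$, and $h\ell=D^{1/2+o(1)}$ by Siegel's theorem. Fix a non-zero real-valued Hecke--Maa{\ss} cusp form $f$ of weight $0$, level $1$ and sign $\epsilon(f)$, and put
\[
\cP_f(A):=\int_{\CC_A}f(z)\frac{|dz|}{\operatorname{Im}z}.
\]
If $J$ denotes the class of $(\sqrt D)$, then $\cP_f(JA)=\epsilon(f)\cP_f(A)$. So all periods vanish when $f$ is odd and $J=1$. In every other case we call $D$ \emph{admissible}. For a character $\chi$ of $\Cl$ with $\chi(J)=\epsilon(f)$, Popa's form \cite[Thm.\ 6.3.1]{Po} of Waldspurger's formula reads
\begin{equation}\label{eq:popa}
L(f\otimes\theta_\chi,1/2)=c_f^+D^{-1/2}\Big|\sum_{A\in\Cl}\chi(A)\cP_f(A)\Big|^2,\qquad c_f^+>0.
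\end{equation}
For imaginary quadratic fields, Michel--Venkatesh \cite{MV2} deduced from Duke's theorem that many of the analogous $L$-values are non-zero. For real fields, equidistribution does not rule out cancellation along each geodesic. This led to the following question, see \cite[Question 1.1]{CN}.

\begin{question}[Michel]\label{q}
Fix $\delta>0$. If $D$ is large and admissible and $h\ge D^\delta$, is $\cP_f(A)\neq0$ for some $A\in\Cl$?
\end{question}

Constantinescu--Nordentoft \cite{CN} gave an answer on average over $D$. Of the roughly $e^X/X$ primitive closed geodesics of length at most $X$, they show that only $O(e^X/X^{5/4})$ have vanishing period. They deduce that a positive proportion of fields, ordered by $\epsilon_D$, have a non-zero period. Bettin--Drappeau--Lee \cite{BDL} supply the input needed to extend the density one statement to all cofinite groups with a cusp. A single field contributes at most $e^{X/2+o(X)}$ geodesics to this count, so even a large power saving would say nothing about a given field. For class group $L$-functions, which correspond to Eisenstein series, Khayutin \cite{Kh2} has non-vanishing results for individual fields of small regulator.

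\subsection{Main results}
We prove that the density one statement holds inside each field whose regulator is not too large. For $B\ge2$ consider the following condition on $D$.
\begin{itemize}
\item[$(\mathrm S_B)$] For every power of two $y\in[(\log D)^B,D]$, at least $y/(4\log y)$ primes in $(y,2y]$ split in $K$.
\end{itemize}
By the main theorem of the preprint \cite{OA}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. Granting this, \emph{every large $D$ satisfies $(\mathrm S_{24})$, and the condition may be deleted from all the statements below}. We keep it visible because nothing else in the paper depends on \cite{OA}. Without \cite{OA}, it holds for all but $O(X^\varepsilon)$ discriminants $D\le X$ once $B\ge B(\varepsilon)$. Both facts are proved in Lemma \ref{lem:split}.

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ and $B\ge2$. There is $c=c(f,\varepsilon,B)>0$ such that for every sufficiently large admissible fundamental discriminant $D$ satisfying $(\mathrm S_B)$ and
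\begin{equation}\label{eq:range}
\ell\le D^{c/\log\log D},
\end{equation}
we have
\[
|\{A\in\Cl:\cP_f(A)=0\}|\le\varepsilon h.
\]
\end{theorem}

Since $h\ell\ll\sqrt D\log D$, this answers Question \ref{q} when $h\ge D^{1/2-c'/\log\log D}$. The range includes all fields with $\epsilon_D\le\exp((\log D)^C)$, for any fixed $C$. The proof also covers enough non-maximal orders to recover, by summing over $D$, the density one statement of \cite{CN} for $f$; see Remark \ref{rem:orders}.

\subsubsection{Applications to non-vanishing of Rankin--Selberg $L$-values}
We obtain a real quadratic version of the theorem of \cite{MV2}.

\begin{corollary}\label{cor:L}
\textup{(i)} There are $c=c(f,B)>0$ and an absolute $\delta_0>0$ with the following property. For every large admissible fundamental $D$ satisfying $(\mathrm S_B)$ and \eqref{eq:range}, at least $D^{\delta_0}$ characters $\chi$ of $\Cl$ have $\chi(J)=\epsilon(f)$ and $L(f\otimes\theta_\chi,1/2)\ne0$.

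\textup{(ii)} Unconditionally, this conclusion holds for all but $O_{f,\varepsilon}(X^\varepsilon)$ admissible fundamental discriminants with $\epsilon_D\le X$.
\end{corollary}

There are $\asymp X$ fundamental discriminants with $\epsilon_D\le X$, so (ii) replaces the positive proportion of \cite{CN} by an exceptional set of size $X^\varepsilon$.

\subsection{Normal distribution}
Both results follow from a central limit theorem for a single field.

\begin{theorem}\label{thm:clt}
Let $D\to\infty$ through admissible fundamental discriminants satisfying $(\mathrm S_B)$ and $\ell\le D^{o(1/\log\log D)}$. Then
\[
V_D:=\frac1h\sum_{A\in\Cl}\cP_f(A)^2=\ell^{1+o(1)},
\]
and for all real $a<b$,
\[
\frac1h\Big|\Big\{A\in\Cl:\frac{\cP_f(A)}{\sqrt{V_D}}\in[a,b]\Big\}\Big|\longrightarrow\frac1{\sqrt{2\pi}}\int_a^be^{-x^2/2}dx.
\]
\end{theorem}

\begin{remark}
We do not settle Question \ref{q} for any fixed $\delta<1/2$. Our saving comes from averaging over the divisors of an integer of size $D^\sigma$, and there are only $D^{O(1/\log\log D)}$ of them. We also obtain no rate in Theorem \ref{thm:main}, so it does not contain the saving $X^{-1/4}$ of \cite{CN}.
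\end{remark}

\subsection{Idea of proof}
The $h$ geodesics together form a compact abelian group $T$. The $k$-th moment of the periods is an integral of $k$-fold correlations on $T$. We therefore need the joint equidistribution of $(xb_1,\dots,xb_k)$, for $x\in T$ and well separated shifts $b_i$, with an error smaller than $\ell^{-k}$. This is Theorem \ref{thm:mix}, a quantitative $k$-fold form of the mixing conjecture of Michel--Venkatesh \cite{MV1}. For two factors and imaginary quadratic fields, the conjecture was proved by Khayutin \cite{Kh1} and Blomer--Brumley--Khayutin \cite{BBK} under hypotheses on zeros of $L$-functions, and recently by Kim \cite{Kim}.

Multiplication by an ideal $\fm$ is recorded by a $k$-tuple of integer matrices of determinant $\Nm\fm$. Suppose that these tuples often lie in a set of small dimension. Commutativity of $T$ imposes a relation modulo $\Nm\fn$ between the matrices attached to $\fm$ and to $\fn$. By expansion in $\SL_2(\Z/N\Z)^k$, few tuples satisfy it. So for longer ideals the dimension is smaller still, and after boundedly many steps it is negative. Hence the joint orbit gives little mass to any set of polynomially small volume. Finally, the average of a test function over many ideals is close to its mean outside such a set.

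Several ingredients are adapted from earlier work. Lemma \ref{lem:basic} is a crude form of Linnik's basic lemma (see \cite{ELMV}) and of the cross-correlation estimate in \cite{Kh1}. Our use of expansion follows Bourgain--Gamburd \cite{BoG} and rests on a theorem of Varj\'u \cite{Va}. Averaging over translations by split primes is used in \cite{BBR} and, with high moments, in \cite{Kim}. The passage from mixing to a Gaussian law by cumulants follows Bj\"orklund--Gorodnik \cite{BjG}.

\subsection{Structure of the paper}
Section \ref{sec:back} contains the background. Section \ref{sec:matrices} shows that the matrices above do not concentrate on subgroups, and Section \ref{sec:mix} proves the mixing theorem. Theorems \ref{thm:main} and \ref{thm:clt} are proved in Section \ref{sec:normal}, and Corollary \ref{cor:L} in Section \ref{sec:L}.

\section{Background}\label{sec:back}
We write $U\preceq V$ if $U\ll_\varepsilon D^\varepsilon V$ for every $\varepsilon>0$. The Frobenius norm of a matrix $v$ is $\|v\|$, and its adjugate is $v^\iota$.

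\subsection{Split primes}
\begin{lemma}\label{lem:split}
\textup{(i)} If no $L(s,\chi_D)$ vanishes in $\operatorname{Re}s>\theta$, where $\frac12\le\theta<1$, then all large $D$ satisfy $(\mathrm S_B)$ with $B=3/(1-\theta)$.

\textup{(ii)} At most $X^{2/B+o(1)}$ fundamental discriminants $D\le X$ fail $(\mathrm S_B)$.
\end{lemma}
\begin{proof}
Part (i) follows from the bound $\sum_{n\le y}\Lambda(n)\chi_D(n)\ll y^\theta\log^2(Dy)$ given by the explicit formula. For (ii) we may assume $X/2<D\le X$ and fix $y$. Let $n\sim y/\log y$ be the number of primes in $(y,2y]$. Failure at $y$ gives $|\sum_{y<p\le2y}\chi_D(p)|\ge n/3$. Put $j=\lceil2\log X/\log y\rceil$. By the large sieve, the $2j$-th powers of these sums add up to $O((2y)^jj!\,n^j)$. So the number of failures is $\ll(18jy/n)^j\le(60\log X)^j\le X^{2/B+o(1)}$.
\end{proof}
From now on $B$ is fixed, and $D$ is large and satisfies $(\mathrm S_B)$. Let $\mathfrak P_y$ be the set of prime ideals above the split primes in $(y,2y]$. We call an integral ideal \emph{split} if its norm is a squarefree product of split primes.

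\subsection{The closed geodesics as a group}
Embed $K$ in the algebra $\R^2$. For $z=(z_1,z_2)$ put $\bar z=(z_2,z_1)$, $\Nm z=z_1z_2$ and $|z|=\max|z_i|$. Let $T$ be the set of lattices of covolume $\sqrt D$ of the form $z\mathfrak a$, with $\mathfrak a$ a fractional ideal. Under multiplication of lattices, $T$ is a compact abelian group with identity $\OO=\OO_K$ and inverse $x\mapsto\bar x$. Let $\mu$ be its Haar probability measure. For an integral ideal $\fm$ we distinguish the sublattice $\fm x\subset x$ from its rescaling $x\fm:=(\Nm\fm)^{-1/2}\fm x\in T$.

Put $a_t=(e^{t/2},e^{-t/2})$ and $w=(-1,1)$. The identity component of $T$ is $T^\circ=\{a_t\OO\}\cong\R/\ell\Z$. We have $T/T^\circ\cong\Cl$, and $w\OO$ has class $J$. Write $x=D^{1/4}\Z^2g_x$, with $g_x\in\SL_2(\R)$ of minimal norm, chosen measurably. The map $x\mapsto g_xi$ takes the components of $T$ to the geodesics $\CC_A$. So if $F(\Z^2g):=f(gi)$, viewed as a function on lattices up to homothety, the periods $\cP_f(A)$ are distributed as
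\[
P(x):=\int_0^\ell F(xa_t)\,dt,\qquad x\in(T,\mu).
\]
We normalize so that $|F|\le1$.

Let $\mathcal I$ be the group of fractional ideals modulo $\Q^\times$, each class being represented by its primitive integral ideal. The group $\GG=\mathcal I\times\{1,w\}\times\{a_t\}$ maps onto $T$. Define heights on $\GG$ and on $T$ by
\[
H(\fn w^ea_t)=\Nm\fn\cdot e^{|t|},\qquad H(b)=\min_{0\ne z\in b}|z|^2\le\sqrt D.
\]
If $0\ne z\in b$, then $\fn=zb^{-1}$ is an integral ideal of norm $|\Nm z|$, and
\begin{equation}\label{eq:vector}
b\text{ is the image of }\bar\fn w^ea_t,\quad\text{where }\Nm\fn\cdot e^{|t|}=|z|^2.
\end{equation}
Every preimage of $b$ arises in this way. Hence $H(b)$ is the least height of a preimage, and $H$ is symmetric and submultiplicative. Irrational elements of $\OO$ have $|z|\ge\sqrt D/2$, so
\begin{equation}\label{eq:inj}
\text{non-trivial elements of }\ker(\GG\to T)\text{ have height at least }D/4.
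\end{equation}
Call $x$ \emph{$Y$-low} if $\|g_x\|\le Y$. Counting ideals, and using $h\ell=D^{1/2+o(1)}$ and $\|g_x\|^2\asymp\sqrt D/H(x)$, we get
\begin{equation}\label{eq:cusp}
\mu\{b:H(b)\le Z\}\preceq ZD^{-1/2},\qquad\mu\{x\text{ is not $Y$-low}\}\preceq Y^{-2}.
\end{equation}

\subsection{The adelic quotient}
Let $U_p\subset\PGL_2(\Z_p)$ be the diagonal subgroup if $p$ splits, the Iwahori subgroup if $p$ ramifies, and the whole group otherwise. Put
\[
\XX=\PGL_2(\Q)\backslash\PGL_2(\mathbb A)/\textstyle\prod_pU_p,
\]
and let $m$ denote the invariant probability measure on $\XX$ and on its powers. A point of $\XX$ is a lattice in $\R^2$ up to homothety, together with an ordered splitting of its $p$-adic completion into two lines for each split $p$, and a sublattice of index $p$ for each ramified $p$. Under $m$, these local structures are independent and uniform given the lattice.

Each $x\in T$ carries such structures, so $T\subset\XX$. The action of $\GG$ on $T$ extends to an $m$-preserving action on $\XX$ by right translations. Split primes act by $\operatorname{diag}(p^{\pm1},1)$ and ramified primes by Atkin--Lehner elements. We let $\GG$ act diagonally on $\XX^k$.

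A function on $\XX^k$ has \emph{level} $q$ if it depends only on the lattices and their structures modulo $q$. A lattice has at most $q^3$ structures modulo $q$. Fix a left-invariant Riemannian metric $d$ on $\SL_2(\R)^k$. We say that $\Phi$ has \emph{complexity at most $Z$} if it has level $q\le Z$ and $|\Phi(yg)-\Phi(y)|\le Z\,d(g,1)$ for all $y,g$. For $\sg\in\GG$, the function $y\mapsto F(y\sg)$ has complexity $O(H(\sg))$.

Let $L^2_{00}$ be the orthogonal complement of the one-dimensional representations in $L^2(\PGL_2(\Q)\backslash\PGL_2(\mathbb A))$. The determinant is surjective on each $U_p$, so $L^2_{00}$ contains the functions of mean zero on $\XX$. We use two consequences of the Gelbart--Jacquet bound \cite{GJ}. First, if $\pi$ is the restriction of $L^2_{00}$ to $\SL_2(\Q_v)$, then $\pi\otimes\bar\pi$ is tempered (see \cite{CHH}). Second, if $\fp$ lies above a split prime $p$ and $\Phi,\Psi\in L^2(\XX^k)$ have level prime to $p$, then
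\begin{equation}\label{eq:gap}
\Big|\int\Phi(y)\Psi(y\fp)\,dm-\int\Phi\,dm\int\Psi\,dm\Big|\le2p^{-1/4}\|\Phi\|_2\|\Psi\|_2.
\end{equation}
Indeed, averaging over the structures at $p$ gives the $k$-th tensor power of the Hecke operator, normalized to fix the constants.

\section{The matrices attached to ideals}\label{sec:matrices}
For $x\in T$ and an integral ideal $\fm$ of norm $M$, put
\[
\gamma(x,\fm)=M^{1/2}g_{x\fm}g_x^{-1},\qquad\xi(x,\fm)=\Z^2\gamma(x,\fm).
\]
Then $\xi(x,\fm)$ is the sublattice $\fm x$ written in the basis of $x$, and $\gamma(x,\fm)$ is an integer matrix of determinant $M$. Its norm is at most $Y^2M^{1/2}$ if $x$ and $x\fm$ are $Y$-low. We have
\begin{equation}\label{eq:cocycle}
\gamma(x,\fm\fn)=\gamma(x\fm,\fn)\gamma(x,\fm),\qquad\gamma(x\fm,\bar\fm)=\gamma(x,\fm)^\iota.
\end{equation}
If $\fn$ is split of norm $N$, we may regard $\xi(x,\fn)$ as a point of $\PP^1(\Z/N\Z)$. When $(M,N)=1$, the inclusion $\fm\fn x\subset\fn x$ gives
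\begin{equation}\label{eq:relation}
\xi(x\fm,\fn)\,\gamma(x,\fm)=\xi(x,\fn)\quad\text{in }\PP^1(\Z/N\Z).
\end{equation}

\subsection{Two counting lemmas}
\begin{lemma}\label{lem:basic}
Let $\fm$ be split of norm $M$, let $v\ne0$ be an integer matrix, let $Y\ge1$, and put $V=Y^2\|v\|$. If $H(b)>\max(M,V)^2$, then
\[
\mu\{x:\ x,xb\text{ are $Y$-low},\ \xi(x,\fm)v\subset\xi(xb,\fm)\}\preceq V^2/M.
\]
\end{lemma}
\begin{proof}
For such $x$, the linear map $\phi=g_x^{-1}vg_{xb}$ sends $x$ into $xb$ and $\fm x$ into $\fm xb$. Write $\phi(z)=\alpha z+\beta\bar z$, so that $|\alpha|,|\beta|\le V$ and $\Nm\alpha-\Nm\beta=\det v$. Let $\OO=\Z[\vartheta]$, and put $\alpha'=(\vartheta-\bar\vartheta)\alpha$ and $\beta'=(\vartheta-\bar\vartheta)\beta$. Then
\[
\alpha'z=\phi(\vartheta z)-\bar\vartheta\phi(z),\qquad\beta'\bar z=\vartheta\phi(z)-\phi(\vartheta z).
\]
Hence $\alpha'\in b$, $\beta'\in x^2b$ and $\beta'\bar\fm\subset\fm x^2b$. As $\fm+\bar\fm=\OO$, we get $\beta'\in\fm x^2b$. Therefore
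\[
\Nm\alpha'+D\det v=\Nm\beta'\equiv0\pmod M.
\]
Also $\beta\ne0$, since otherwise $0\ne\alpha\in b$ and $H(b)\le V^2$.

In a reduced basis of $b$, the coordinates of $\alpha'$ are $\ll V\sqrt DH(b)^{-1/2}$ and $\ll VH(b)^{1/2}$. Both bounds exceed $M$. The norm form on $b$ has discriminant $D$, so the congruence has at most $2p$ solutions modulo each $p\mid M$. There are thus $\preceq V^2\sqrt D/M$ choices for $\alpha'$.

Each choice determines the non-zero integer $\Nm\beta'$. By \eqref{eq:vector}, $x^2b$ then lies in one of $\preceq1$ arcs of length $O(\log D)$. By genus theory the squares have index $\preceq1$ in $T$, so $x$ lies in a set of measure $\preceq D^{-1/2}$.
\end{proof}

Suppose that $Y^2\le M\le D^{1/6}$. Take $v=1$ and integrate over $b$, using \eqref{eq:cusp} when $H(b)\le2M^2$. We find that two independent points of $T$ are $Y$-low and have the same $\xi(\cdot,\fm)$ with probability $\preceq Y^4/M$. By Cauchy--Schwarz, for every set $\cS$ of matrices,
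\begin{equation}\label{eq:linnik}
\mu\{x\text{ is $Y$-low},\ \gamma(x,\fm)\in\cS\}\preceq Y^2(|\cS|/M)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:quadric}
Consider the integer matrices of determinant $M\ne0$ and norm at most $R$. An affine hyperplane contains $O_\varepsilon(R^{1+\varepsilon})$ of them. The intersection of a symmetric convex body $\mathcal K$ with a sublattice of index $I$ in $M_2(\Z)$ contains $\ll_\varepsilon(1+(\operatorname{vol}\mathcal K/I)^{1/4})R^{1+\varepsilon}$ of them.
\end{lemma}
\begin{proof}
We may assume that the hyperplane is spanned by integer points of norm $O(R)$. Parametrize its integer points by a reduced basis, with coordinates $y_1,y_2,y_3\ll R$. The quadratic part of the determinant has rank at least $2$ there. After a bounded unimodular substitution it is non-degenerate on $y_3=0$. Completing squares turns the equation into $u_1^2-\Delta u_2^2=n(y_3)$, where $\Delta\ne0$, $n$ is a polynomial of degree at most $2$, and all quantities are integers of size $R^{O(1)}$. The quadric $\det=M$ contains no complex plane, so $n$ is not identically zero. There are $O(R^\varepsilon)$ solutions for each $y_3$ with $n(y_3)\ne0$, and $O(R)$ for each root of $n$. This proves the first claim.

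By Minkowski's theorem applied to the polar body, some non-zero vector of the dual lattice is $\ll(\operatorname{vol}\mathcal K/I)^{1/4}$ on $\mathcal K$. Summing over its level sets gives the second claim.
\end{proof}

\subsection{Non-concentration on subgroups}
\begin{lemma}\label{lem:nc}
There is an absolute $c_0\in(0,\frac1{24}]$ such that the following hold whenever $\fm$ is split of norm $M\le D^{1/6}$ and $Q\le M^2$ is squarefree.

\textup{(a)} If a linear form $\lambda$ is non-zero modulo each $p\mid Q$, then $\mu\{\lambda(\gamma(x,\fm))\equiv0\bmod Q\}\preceq Q^{-1/24}$.

\textup{(b)} If $H(b)\ge M^3$ and $u,v\in\GL_2(\Z/Q\Z)$, then $\mu\{\gamma(xb,\fm)\equiv u\gamma(x,\fm)v\bmod Q\}\preceq Q^{-c_0}$.
\end{lemma}
\begin{proof}
(a) Put $Y=Q^{1/48}$ and $R=Y^2M^{1/2}$. By Lemma \ref{lem:quadric}, the congruence has $\preceq R^2Q^{-1/4}$ solutions of determinant $M$ and norm at most $R$. So \eqref{eq:cusp} and \eqref{eq:linnik} give the bound $Y^{-2}+Y^4Q^{-1/8}$.

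(b) Let $y\asymp Q^{1/4000}$ be a power of two. We may assume $y\ge(\log D)^B$, as otherwise the claim is trivial. We first treat ideals that are much smaller than the modulus, and then reduce to that case.

\emph{Step 1.} Let $\fs$ be split of norm $S\asymp y^2$, let $Q'\mid Q$ with $Q'\ge Q^{1/3}$, and fix a sign. Writing $s=\gamma(x,\fs)$ and $s'=\gamma(xb,\fs)$, we claim that
\begin{equation}\label{eq:short}
\mu\{x:sv\equiv\pm vs'\bmod Q'\}\preceq S^{-1/48}.
\end{equation}
Put $Y=S^{1/96}$ and $R=Y^2S^{1/2}$. By \eqref{eq:cusp} we may assume that $x$, $xb$, $x\fs$ and $xb\fs$ are $Y$-low. Consider the linear system $sv_0=\pm v_0s'$ in the unknown matrix $v_0$, taken over all pairs $(s,s')$ that occur. Its $4\times4$ minors are divisible by $Q'$ and are $O(R^4)$, so they vanish. Hence it has a primitive integer solution $v_0$. With $n=\det v_0$ we have $v_0^\iota sv_0=\pm ns'$.

If $n=0$, this confines $s$ to a hyperplane. If $n\ne0$, it confines $s$ to a sublattice of index $|n|$, by the Smith normal form of $v_0$. It also confines $s$ to a symmetric convex body of volume $\ll R^4|n|/\|v_0\|^2$, since $s\mapsto v_0^\iota sv_0$ has operator norm $\asymp\|v_0\|^2$. So if $n=0$ or $\|v_0\|\ge S^{1/4}$, Lemma \ref{lem:quadric} leaves $\preceq R^2S^{-1/8}$ values of $s$, and \eqref{eq:linnik} gives the bound $Y^4S^{-1/16}=S^{-1/48}$. If $\|v_0\|<S^{1/4}$, we note that $\xi(x,\fs)v_0=\Z^2v_0s'\subset\xi(xb,\fs)$, and Lemma \ref{lem:basic} gives the bound $Y^4S^{-1/2}$. This proves \eqref{eq:short}.

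\emph{Step 2.} Let $E$ be the set in (b). Let $\fs$ be a product of two independent uniform elements of $\mathfrak P_y$. Averaging over $\mathfrak P_y$ is self-adjoint on $L^2(T)$, so $E_\fs=\{x\in E:x\fs\in E\}$ has expected measure at least $\mu(E)^2$. Outside probability $\preceq1/y$, the ideal $\fs$ is split and prime to $Q$. It therefore suffices to show $\mu(E_\fs)\preceq y^{-1/24}$ for such $\fs$.

For $x\in E_\fs$ put $\gamma=\gamma(x,\fm)$, $t=\gamma(x\fm,\fs)$ and $t'=\gamma(xb\fm,\fs)$. By \eqref{eq:cocycle}, $\gamma(x\fs,\fm)=t\gamma s^{-1}$, and likewise at $xb$. Hence $t'u\gamma vs'^{-1}\equiv ut\gamma s^{-1}v$, that is,
\[
(t^{-1}u^{-1}t'u)\,\gamma\equiv\gamma\,(s^{-1}vs'v^{-1})\pmod Q.
\]
Discarding measure $\preceq y^{-2}$, we may assume that all eight points involved are $y$-low. This leaves $O(y^{48})$ quadruples $(s,s',t,t')$. For a given quadruple, the displayed equation in $\gamma$ is trivial modulo $p$ only if $s^{-1}vs'v^{-1}$ is scalar, hence $\pm1$, modulo $p$. So $Q=Q_0Q_+Q_-$, where the equation is non-trivial modulo each $p\mid Q_0$, and $sv\equiv\pm vs'\bmod Q_\pm$.

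By (a), the quadruples with $Q_0\ge Q^{1/3}$ contribute $\preceq y^{48}Q^{-1/72}\ll1/y$. The others contribute $\preceq y^{-1/24}$, by \eqref{eq:short} summed over the divisors of $Q$.
\end{proof}

Until the end of Section \ref{sec:mix} we fix $k\ge1$ and $0<\eta\le1/2$, and we consider shifts
\begin{equation}\label{eq:sep}
b_1,\dots,b_k\in T\quad\text{with}\quad H(b_i/b_j)\ge D^\eta\text{ for }i\ne j.
\end{equation}
We write $x\bb=(xb_i)_i\in\XX^k$, $\bg(x,\fm)=(\gamma(xb_i,\fm))_i$ and $\bx(x,\fm)=(\xi(xb_i,\fm))_i$.

\begin{proposition}\label{prop:subgroup}
There is $\varepsilon_0=\varepsilon_0(k)>0$ such that the following holds for fixed $\tau>0$ and large $D$. Let $\fm$ be split of norm $M\le D^{\eta/3}$. Let $N\le M^2$ be squarefree and prime to $M$, with all prime factors at least $D^\tau$, and put $G=\SL_2(\Z/N\Z)^k$. Then for every proper subgroup $G'<G$ and every $g\in\GL_2(\Z/N\Z)^k$,
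\[
\mu\{x:\bg(x,\fm)\in gG'\}<[G:G']^{-\varepsilon_0}.
\]
\end{proposition}
\begin{proof}
Let $N_1$ be the product of the primes $p\mid N$ for which the image $G'_p$ of $G'$ in $\SL_2(\F_p)^k$ is proper. By Goursat's lemma $G'$ surjects onto $\SL_2(\Z/(N/N_1)\Z)^k$. So $N_1\ge D^\tau$ and $[G:G']\le N_1^{3k}$.

A subgroup of a product of finite perfect groups which surjects onto each pair of factors is the whole product \cite[Lemma 5.2.2]{Ri}. Thus for $p\mid N_1$ there are two possibilities. Either some coordinate projection of $G'_p$ is proper, and by Dickson's classification it lies in at most $120$ linear hyperplanes of $M_2(\F_p)$. Or, by Goursat's lemma, there are $i<j$ and $v\in\GL_2(\F_p)$ with $g_j'=\pm v^{-1}g_i'v$ for all $g'\in G'_p$.

The same possibility, with the same indices, occurs at all primes of some divisor $Q\ge N_1^{1/k^2}$. By Lemma \ref{lem:nc} and the Chinese remainder theorem, the measure in question is $\preceq N_1^{-c_0/k^2}$. We may take $\varepsilon_0=c_0/(6k^3)$.
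\end{proof}

We now apply the following case of \cite[Thm.\ 3]{Va}. Its hypotheses are checked in Section 4 of that paper for products of groups $\SL_2(\F_p)$ in which each factor occurs boundedly often.

\begin{theorem}[Varj\'u]\label{thm:varju}
For $k\ge1$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $G=\SL_2(\Z/N\Z)^k$, where $N$ is squarefree with sufficiently large prime factors. Let $\nu,\nu'$ be probability measures on $G$ such that $\|\nu\|_2>|G|^{-1/2+\varepsilon}$ and $\nu(gG')<[G:G']^{-\varepsilon}$ for all cosets of proper subgroups. Then $\|\nu*\nu'\|_2\ll_{k,\varepsilon}\|\nu\|_2^{1/2+\delta}\|\nu'\|_2^{1/2}$.
\end{theorem}

\begin{corollary}\label{cor:flat}
For $\beta>0$ there is an even $r=r(k,\beta)$ such that the following holds for large $D$. Let $N$ and each of $\fm_1,\dots,\fm_r$ be as in Proposition \ref{prop:subgroup}, and let $x_1,\dots,x_r\in T$ be independent and uniform. Then for all $\bx,\bx'\in\PP^1(\Z/N\Z)^k$,
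\[
\operatorname{Prob}\big(\bx'\,\bg(x_r,\fm_r)\cdots\bg(x_1,\fm_1)=\bx\big)\le N^{-k+\beta}.
\]
\end{corollary}
\begin{proof}
Put $d_j=\operatorname{diag}(\Nm(\fm_1\cdots\fm_j),1)$ and $\varepsilon=\min(\varepsilon_0,\beta/6k)$. The laws of $d_j^{-1}\bg(x_j,\fm_j)d_{j-1}$ are measures on $G$ satisfying the coset condition of Theorem \ref{thm:varju}. This condition is preserved by convolution. Let $A_i$ be the supremum of the $L^2$-norms of convolutions of $2^i$ measures satisfying it. Then $A_0\le|G|^{-\varepsilon/2}$ and $A_{i+1}\le\max(|G|^{-1/2+\varepsilon},O(A_i^{1+\delta}))$. So $A_i\le|G|^{-1/2+\varepsilon}$ for some $i=i(k,\beta)$. With $r=2^{i+1}$, the $r$-fold convolution is at most $|G|^{-1+2\varepsilon}$ pointwise. The event in question is a coset of a subgroup of index at least $N^k$, and $|G|^{2\varepsilon}\le N^\beta$.
\end{proof}

\section{Multiple mixing}\label{sec:mix}
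\begin{theorem}\label{thm:mix}
There is $\sigma=\sigma(k,\eta,B)>0$ such that for all large $D$ satisfying $(\mathrm S_B)$, all shifts \eqref{eq:sep}, and all $\Phi:\XX^k\to[-1,1]$ of complexity at most $D^\sigma$,
\[
\Big|\int_T\Phi(x\bb)\,d\mu(x)-\int_{\XX^k}\Phi\,dm\Big|\le D^{-\sigma/\log\log D}.
\]
\end{theorem}

\subsection{Lowering the dimension}
We work along a sequence $D\to\infty$, and call a probability \emph{substantial} if it is at least $D^{-o(1)}$. Let $L\asymp D^\tau$ be a power of two, with $\tau>0$ fixed. A \emph{random ideal of length $u$} is a product of $u$ independent uniform elements of $\mathfrak P_L$. For fixed $u$ it is split outside probability $\preceq1/L$. Consider the following statement.
\begin{itemize}
\item[$\mathrm C(u,\alpha)$:] There are sets $\cS_\fm$, all of size at most $L^{u\alpha}D^{o(1)}$, such that $\bg(x,\fm)\in\cS_\fm$ with substantial probability, for $x\in T$ uniform and $\fm$ random of length $u$.
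\end{itemize}
It is false for $\alpha<0$, since the sets are then empty.

\begin{lemma}\label{lem:drop}
Let $\beta>0$, $r=r(k,\beta)$, $\alpha\le k-2\beta$ and $u\tau<\eta/3$. Then $\mathrm C(u,\alpha)$ implies $\mathrm C\big((r+1)u,\alpha-\frac\beta{r+1}\big)$.
\end{lemma}
\begin{proof}
Let $\Theta$ be $2\max|\cS_\fm|$ divided by the probability in $\mathrm C(u,\alpha)$, so that $\Theta\le L^{u\alpha}D^{o(1)}$. Call a value of $\bg(\cdot,\fm)$ \emph{heavy} if it is taken on a set of measure at least $1/\Theta$. Each $\fm$ has at most $\Theta$ heavy values. Let $\psi_\fm(x)$ be the indicator that $\bg(x,\fm)$ is heavy. By the choice of $\Theta$, the quantity $\E_\fm\int\psi_\fm\,d\mu$ is substantial.

By \eqref{eq:cocycle} we have $\psi_{\bar\fm}(x\fm)=\psi_\fm(x)$. So the operator $W\phi(x)=\E_\fm\,\psi_\fm(x)\phi(x\fm)$ is self-adjoint on $L^2(T)$. Since $r$ is even and $\E_\fn\psi_\fn=W1$, Jensen's inequality and the spectral theorem give
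\[
\E_\fn\langle W^r\psi_\fn,\psi_\fn\rangle=\E_\fn\|W^{r/2}\psi_\fn\|^2\ge\langle W^{r+2}1,1\rangle\ge\langle W1,1\rangle^{r+2}.
\]
Take independent random ideals $\fm_1,\dots,\fm_r,\fn$ of length $u$, and put $x_j=x\fm_1\cdots\fm_j$. The inequality says that, with substantial probability, all of
\[
\bg_j=\bg(x_{j-1},\fm_j)\quad(1\le j\le r),\qquad\boldsymbol\delta=\bg(x_0,\fn),\qquad\boldsymbol\delta'=\bg(x_r,\fn)
\]
are heavy. We may also require $\fm_1\cdots\fm_r\fn$ to be split.

Fix such ideals, and let $N=\Nm\fn\asymp L^u$. By \eqref{eq:cocycle} and \eqref{eq:relation},
\[
\bg(x,\fm_1\cdots\fm_r\fn)=\boldsymbol\delta'\bg_r\cdots\bg_1,\qquad\bx'\bg_r\cdots\bg_1=\bx,
\]
where $\bx,\bx'\in\PP^1(\Z/N\Z)^k$ are determined by $\boldsymbol\delta,\boldsymbol\delta'$. There are at most $\Theta^2$ heavy pairs $(\boldsymbol\delta,\boldsymbol\delta')$. In the setting of Corollary \ref{cor:flat}, each tuple of heavy values $(\bg_j)$ has probability at least $\Theta^{-r}$. So for each pair, at most $\Theta^rN^{-k+\beta}$ heavy tuples satisfy the second equation. Hence the product takes at most
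\[
\Theta^{r+2}N^{-k+\beta}\le L^{u((r+1)\alpha-\beta)}D^{o(1)}
\]
values on our event. An ideal of length $(r+1)u$ has boundedly many factorizations $\fm_1\cdots\fm_r\fn$, so the lemma follows.
\end{proof}

\subsection{Sets of small volume}
\begin{proposition}\label{prop:thin}
There are $\sigma_0,c>0$, depending on $k,\eta,B$, such that the following holds for large $D$, with $Z=D^{\sigma_0}$. Let $E,E^+\subset\XX^k$ have level $q\le Z$. Suppose that $Eg\subset E^+$ whenever $d(g,1)\le1/Z$, and that $m(E^+)\le Z^{-1/100}$. Then $\mu\{x:x\bb\in E\}\le D^{-c}$.
\end{proposition}
\begin{proof}
Put $u=800k$, $\beta=1/(64u)$, $r=r(k,\beta)$ and $n=\lceil k(r+1)/\beta\rceil$. Choose $\sigma_0$ with $32k\sigma_0u(r+1)^n<\eta/3$, and take $L\asymp Z^{32k}$. If no $c$ works, then $\mu\{x\bb\in E\}$ is substantial along some sequence. We will deduce $\mathrm C(u,k-2\beta)$. Then $n$ applications of Lemma \ref{lem:drop} give a negative exponent, which is a contradiction.

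Let $\fl_1,\dots,\fl_u\in\mathfrak P_L$ be independent and uniform, with product $\fm$. By Jensen's inequality, with substantial probability $x\bb\fl_j\in E$ for all $j$. By \eqref{eq:cusp}, we may require in addition that $\fm$ is split and that all $xb_i$ and $xb_i\fm$ are $Y$-low, for a suitable $Y=D^{o(1)}$.

Cover $\{g\in\SL_2(\R)^k:\|g_i\|\le Y\}$ by $Z^{3k}D^{o(1)}$ balls of radius $1/2Z$. Each injects into $(\PSL_2(\Z)\backslash\PSL_2(\R))^k$. A ball, together with $k$ structures modulo $q$ on $\Z^2$, defines a \emph{cell} $C\subset\XX^k$. There are at most $Z^{7k}$ cells, and $m(C)\gg Z^{-6k}$.

Let $\fl\in\mathfrak P_L$ have norm $l$. Each $y\in C$ determines a $k$-tuple $\bx(y)$ of sublattices of index $l$ in $\Z^2$, namely those corresponding to $y\fl$. Let $\Xi(C,\fl)$ be the set of values $\bx(y)$ with $y\in C$ and $y\fl\in E$. If $y'\in C$ and $\bx(y')\in\Xi(C,\fl)$, then $y'\fl\in E^+$. So \eqref{eq:gap} gives
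\[
m(C)\frac{|\Xi(C,\fl)|}{(l+1)^k}\le m(C)m(E^+)+2L^{-1/4},
\]
and hence $|\Xi(C,\fl)|\ll L^kZ^{-1/100}$.

On our event, $\bx(x,\fm)=\bigcap_j\bx(x,\fl_j)$ therefore takes
\[
\ll Z^{7k}(L^kZ^{-1/100})^u\asymp L^{u(k-2\beta)}
\]
values for each $\fm$. Two matrices of determinant $M$ and norm at most $Y^2M^{1/2}$ with the same row lattice differ by an element of $\SL_2(\Z)$ of norm at most $Y^4$. So each value of $\bx$ allows $D^{o(1)}$ values of $\bg$, and $\mathrm C(u,k-2\beta)$ holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mix}}
Let $\Phi$ have complexity at most $Z^{1/2}$, and put $\Phi_0=\Phi-\int\Phi\,dm$. Let $R$ be the least power of two with $R\ge(\log D)^B$, and put $s=\lfloor\log Z/(2\log2R)\rfloor$. By $(\mathrm S_B)$ there are $\fp_1,\dots,\fp_s\in\mathfrak P_R$ with distinct norms not dividing the level of $\Phi$. Define
\[
\Phi_j(y)=\tfrac12\big(\Phi_{j-1}(y)+\Phi_{j-1}(y\fp_j)\big).
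\]
Then $\Phi_s$ has level at most $Z$ and Lipschitz constant at most $Z^{1/2}$. As $\mu$ is translation invariant, $\int\Phi_s(x\bb)\,d\mu=\int\Phi_0(x\bb)\,d\mu$.

Define $\nu$ by $2^{-\nu}=2R^{-1/4}$. By \eqref{eq:gap} we have $\|\Phi_j\|_2\le2(4/5)^j$, all norms being taken with respect to $m$. We claim that
\[
\|\Phi_j\|_\nu\le K_j:=2^{\nu/2+1}(4/5)^j.
\]
This is clear for $j=0$. For the induction step, put $U=\Phi_{j-1}$ and $V=\Phi_{j-1}(\cdot\,\fp_j)$. Distinguishing whether $|U|$ and $|V|$ are within a factor $2$ of each other, we have
\[
|\Phi_j|^\nu\le(3/4)^\nu(|U|^\nu+|V|^\nu)+(3/2)^\nu|UV|^{\nu/2}.
\]
By \eqref{eq:gap} and H\"older's inequality,
\[
\int|UV|^{\nu/2}\le\Big(\int|U|^{\nu/2}\Big)^2+2^{-\nu}\|U\|_\nu^\nu\le\|U\|_2^2\|U\|_\nu^{\nu-2}+2^{-\nu}\|U\|_\nu^\nu\le2^{1-\nu}K_{j-1}^\nu.
\]
Hence $\|\Phi_j\|_\nu^\nu\le4(3/4)^\nu K_{j-1}^\nu\le K_j^\nu$, as claimed.

Put $\delta=(9/10)^s$, $E=\{|\Phi_s|>2\delta\}$ and $E^+=\{|\Phi_s|>\delta\}$. Since $\frac13\log R\le\nu=o(s)$, Markov's inequality gives
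\[
m(E^+)\le\big(2^{\nu/2+1}(8/9)^s\big)^\nu\le e^{-\nu s/10}\le Z^{-1/100}.
\]
Since $\delta=D^{-o(1)}>Z^{-1/2}$, Proposition \ref{prop:thin} applies. It gives $|\int\Phi_s(x\bb)\,d\mu|\le2\delta+2D^{-c}$. The theorem follows because $s\gg\log D/\log\log D$.\qed

\section{Normal distribution and non-vanishing of geodesic periods}\label{sec:normal}
We now work along a sequence as in Theorem \ref{thm:clt}. The letter $\rho$ denotes $D^{-c/\log\log D}$, where $c>0$ depends only on fixed parameters. Thus $\ell^C\rho\to0$ for each fixed $C$. Note also that $\ell\ge\log(D/4)\to\infty$.

\subsection{Cumulants}
The joint cumulant of $k$ random variables is multilinear and is a polynomial in their mixed moments. It vanishes if the variables split into two independent non-empty families. So for variables bounded by $1$, it is $O_k(\delta)$ as soon as all mixed moments factor across such a splitting up to an error $\delta$.

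\begin{lemma}\label{lem:haar}
For $k\ge2$ there is $c_k>0$ such that, for $\sg_1,\dots,\sg_k\in\GG$, the joint cumulant of the functions $F(y\sg_i)$ on $(\XX,m)$ is $\ll(\max_{i,j}H(\sg_i/\sg_j))^{-c_k}$, uniformly in $D$.
\end{lemma}
\begin{proof}
Let $v$ be a place and let $R_\pm\in|\Q_v^\times|$. Let $\Pi_v^+$ and $\Pi_v^-$ be the averages over the upper and lower unipotent matrices whose entry has absolute value at most $R_+$ and $R_-$ respectively. We claim that on $L^2_{00}$,
\begin{equation}\label{eq:pi}
\|\Pi_v^-\Pi_v^+\|\le\sqrt2\,(R_+R_-)^{-1/8}.
\end{equation}
By Cauchy--Schwarz, the square of this norm is at most the norm on $\pi\otimes\bar\pi$, and hence at most the norm on the regular representation; this is the transfer argument of \cite{Ne}. By Herz's majorization principle, the latter is at most the norm on $L^2(\Q_v^2)$. There the operators average over $(x+sy,y)$ and $(x,y+sx)$. Let $\Omega=\{|x|\le(R_+/R_-)^{1/2}|y|\}$. The functions $\Pi_v^+1_\Omega$ and $\Pi_v^-1_{\Omega^c}$ are at most $(R_+R_-)^{-1/2}$ almost everywhere. By Cauchy--Schwarz, $\Pi_v^+$ on $L^2(\Omega)$ and $\Pi_v^-$ on $L^2(\Omega^c)$ have norm at most $(R_+R_-)^{-1/4}$. Both operators are self-adjoint contractions, so inserting $1_\Omega+1_{\Omega^c}$ between them gives \eqref{eq:pi}.

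Since $F$ is invariant under $\PGL_2(\widehat\Z)$, we can write $F(y\sg_i)=F(y\operatorname{diag}(r_i,1))$ for ideles $r_i$ with $H(\sg_i/\sg_j)=\prod_v\max(|r_i/r_j|_v,|r_j/r_i|_v)$. For a non-empty proper subset $I\subset\{1,\dots,k\}$ put
\[
S_v(I)=\max\Big(1,\ \min_{i\in I}|r_i|_v\big/\max_{j\notin I}|r_j|_v\Big).
\]
Then $\prod_IS_v(I)=\max_{i,j}|r_i/r_j|_v$. So we can fix $I$ with $\prod_vS_v\ge(\max H(\sg_i/\sg_j))^{2^{-k}}$. Let $\Phi$ be a product of some of our functions with $i\in I$, minus its mean. Let $\Psi$ be formed in the same way from the complement of $I$.

At a prime with $S_p>1$, take $R_+=\min_{i\in I}|r_i|_p$ and $R_-=1/\max_{j\notin I}|r_j|_p$. Then $\Pi_p^+\Phi=\Phi$ and $\Pi_p^-\Psi=\Psi$. Operators at different primes commute, so
\[
|\langle\Phi,\Psi\rangle|\ll\prod_{p:S_p>1}\sqrt2S_p^{-1/8}\ll\prod_pS_p^{-1/16}.
\]
If $S_\infty>1$, take the analogous radii at infinity, each multiplied by $S_\infty^{-1/4}$. The two invariances then hold up to $O(S_\infty^{-1/4})$, and $|\langle\Phi,\Psi\rangle|\ll S_\infty^{-1/16}$. The better of these two bounds proves the lemma.
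\end{proof}

\begin{lemma}\label{lem:cum}
For $k\ge2$ and arbitrary $b_1,\dots,b_k\in T$, the joint cumulant of the functions $F(xb_i)$ on $(T,\mu)$ is $\ll(\max_{i,j}H(b_i/b_j))^{-c_k}+\rho$.
\end{lemma}
\begin{proof}
Put $\eta_0=1/10$, and let $2k\eta_{n+1}$ be the minimum of $\eta_n$ and the numbers $\sigma(k',\eta_n,B)$ for $k'\le k$. For some $n\le k^2$, no $H(b_i/b_j)$ lies in $(D^{\eta_{n+1}},D^{\eta_n}]$. Then $H(b_i/b_j)\le D^{\eta_{n+1}}$ is an equivalence relation. Write each $b_i$ as the representative of its class times an element $\sg_i\in\GG$ of height at most $D^{\eta_{n+1}}$.

Apply Theorem \ref{thm:mix} with the representatives as shifts. Up to $O(\rho)$, all mixed moments are those of the functions $F(y\sg_i)$, with an independent $y\in\XX$ for each class. If there are several classes, the cumulant is therefore $O(\rho)$. If there is one class, we use Lemma \ref{lem:haar} and $H(\sg_i/\sg_j)\ge H(b_i/b_j)$.
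\end{proof}

\subsection{Principal ideals of small norm}
A point $a_t\OO$ far along the principal geodesic can have small height, because of principal ideals of small norm. Let $\Lambda$ be the subgroup of $\mathcal I\times\{1,w\}$ that maps into $T^\circ$, and put $n(Z)=|\{\lambda\in\Lambda:H(\lambda)\le Z\}|$.

\begin{lemma}\label{lem:principal}
For every $\varepsilon>0$ and $1\le Z\le D^{1/3}$ we have $n(Z)\ll_\varepsilon(Z\ell)^\varepsilon$.
\end{lemma}
\begin{proof}
By \eqref{eq:inj}, the arcs $\{\lambda a_t:0\le t<1\}$ with $H(\lambda)\le D^{1/3}$ have disjoint images in $T^\circ$. So $n(D^{1/3})\le\ell$. Fix an odd $j\ge4/\varepsilon$. If $Z^{j^j}>D^{1/3}$ we are done, since $\ell=D^{o(1)}$.

Otherwise, sort the elements of height at most $Z$ into classes modulo $j$-th powers in $\Lambda$, and let $\mathcal R$ contain one element from each class. Taking $j$-th powers is injective on $\Lambda$. So the products $\prod_{i=0}^{j-1}\lambda_i^{j^i}$ with $\lambda_i\in\mathcal R$ are distinct, and $|\mathcal R|^j\le n(D^{1/3})\le\ell$.

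Two elements of the same class differ by $\lambda^j$, where the part of $\lambda$ at split primes has norm at most $Z^{2/j}$. This part determines $\lambda$ up to the torsion subgroup of $\Lambda$, which has order $4$ by genus theory. Hence $n(Z)\le4Z^{4/j}\ell^{1/j}$.
\end{proof}

\subsection{The variance}
The elements of $\Lambda$ contribute to the main term of $V_D$, with either sign. We remove them with a mollifier.

\begin{proposition}\label{prop:var}
We have $V_D\ge\ell^{1-o(1)}$.
\end{proposition}
\begin{proof}
Since $f$ is a Hecke eigenform, $\varphi(\sg):=\int F(y)F(y\sg)\,dm$ is a product of spherical functions:
\[
\varphi(\fn w^ea_t)=\epsilon(f)^e\varphi_\infty(t)\prod_p\varphi_p(j_p)\ll H(\fn a_t)^{-1/5}.
\]
Here $j_p$ is the exponent of $\fn$ at $p$, which lies in $\Z$ for split $p$ and in $\Z/2\Z$ for ramified $p$. If $f$ has eigenvalue $\frac14+t_f^2$, then $t_f$ is real and $\varphi_\infty(t)=\|F\|_2^2P_{-1/2+it_f}(\cosh t)$. So
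\[
\varsigma:=\int_\R\varphi_\infty(t)\,dt=\frac{\|F\|_2^2\,|\Gamma(\frac14+\frac{it_f}2)|^4}{2\pi|\Gamma(\frac12+it_f)|^2}>0.
\]
Let $\theta_p=\varphi_p(1)=\lambda_f(p)\sqrt p/(p+1)$, so that $|\theta_p|\le0.96$ by \cite{GJ}. For split $p$ and $|z|=1$, the Hecke recursion gives
\[
\sum_{j\in\Z}\varphi_p(j)z^j=\frac{(1-p^{-2})(1-\theta_p^2)}{|1-\lambda_f(p)p^{-1/2}z+p^{-1}z^2|^2}.
\]
Hence $\varphi_p$ has a convolution inverse $\nu_p$, supported on $|j|\le2$, with $\|\nu_p\|_1\ll1$. For ramified $p$ the inverse is $\nu_p=(1,-\theta_p)/(1-\theta_p^2)$.

Fix $\varepsilon>0$ and put $W=\ell^\varepsilon$. Let $\mathbf e$ be the unit mass at the identity of $\mathcal I$. Define a function $\kappa$ on $\mathcal I$ as the sum of the convolution products $\prod_{p\mid d}(\nu_p-\mathbf e)$, over squarefree $d\le W$ without inert factors. It is symmetric, it is supported on heights at most $W^2$, and $\|\kappa\|_1\ll W^2$. The function $(\nu_p-\mathbf e)*\varphi_p$ vanishes at $0$ and equals $-\varphi_p$ elsewhere. So for $\lambda\in\Lambda$,
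\begin{equation}\label{eq:moll}
\sum_\fm\kappa(\fm)\varphi(\fm\lambda a_t)=\varphi(\lambda a_t)\sum_{d\mid H(\lambda),\ d\le W}\text{\rm M\"ob}(d),
\end{equation}
where $\text{\rm M\"ob}$ is the M\"obius function.

Put $\eta=\frac13\min(\sigma(1,\frac12,B),\frac1{10})$, and let $H(\fm)\le W^2\le D^{\eta/2}$. Consider $\int F(x)F(xb\fm)\,d\mu$. If $H(b)>D^\eta$, then $H(b\fm)>D^{\eta/2}$, and the integral is $O(\rho)$ by Theorem \ref{thm:mix} with $k=2$. Otherwise $b$ has a unique preimage $\sg$ of height at most $D^\eta$, by \eqref{eq:inj}, and the integral is $\varphi(\fm\sg)+O(\rho)$ by the case $k=1$. Integrating over $b\in T^\circ$, we obtain
\[
\frac1\ell\int_TP(x)P(x\fm)\,d\mu=\sum_{\lambda\in\Lambda}\int_{H(\lambda a_t)\le D^\eta}\varphi(\fm\lambda a_t)\,dt+O(\ell\rho).
\]
Multiply by $\kappa(\fm)$, sum over $\fm$, and use \eqref{eq:moll}. The terms with $1<H(\lambda)\le W$ vanish. Those with $W<H(\lambda)\le D^\eta$ contribute $\ll\sum H(\lambda)^{-1/6}=o(1)$, by Lemma \ref{lem:principal}. The elements of height $1$ are $\lambda=1$ and, if $J=1$, also $\lambda=w$. Since $D$ is admissible, they contribute $\varsigma+o(1)$ or $2\varsigma+o(1)$. By Cauchy--Schwarz, the left-hand side is at most $\|\kappa\|_1V_D/\ell$. Hence $V_D\gg\ell^{1-2\varepsilon}$.
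\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:clt}}
\begin{proof}[Proof of Theorem \ref{thm:clt}]
The mean of $P$ is $O(\ell\rho)$, by Theorem \ref{thm:mix} with $k=1$. For $k\ge2$, the $k$-th cumulant of $P$ is the integral over $[0,\ell]^k$ of the joint cumulant of the functions $F(xa_{t_i})$. Put $Z=\ell^{k/c_k}$. By Lemma \ref{lem:principal}, the set of $t\in\R/\ell\Z$ with $H(a_t\OO)\le Z$ has length at most $2n(Z)\log Z\le\ell^{o(1)}$. By Lemma \ref{lem:cum}, the $k$-th cumulant is therefore
\[
\ll\ell^{1+o(1)}+\ell^k(Z^{-c_k}+\rho)\ll\ell^{1+o(1)}.
\]
The case $k=2$ and Proposition \ref{prop:var} give $V_D=\ell^{1+o(1)}$. It follows that the second cumulant of $P/\sqrt{V_D}$ tends to $1$ and all the others tend to $0$. The Gaussian law is determined by its moments, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If no $c$ works, there is a sequence of counterexamples with $D\to\infty$ and $c\to0$. This contradicts Theorem \ref{thm:clt}, since the Gaussian law has no atom at $0$.
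\end{proof}

\begin{remark}\label{rem:orders}
The proof also applies to orders of discriminant $D$ with conductor $D^{o(1)}$ and $\epsilon_D\le D^{3/4}$. We indicate the changes; this remark is not used elsewhere. One works with invertible ideals, and uses only split primes in the definition of $\XX$. There are still $\preceq1$ ideals of each norm up to $D^2$, so Sections \ref{sec:matrices} and \ref{sec:mix} are unchanged. If $|t|\le\ell/2$ and $H(a_t\OO)\le D^{1/10}$, the shortest vector of $a_t\OO$ comes from a rational integer, so only the trivial ideal occurs in the present section.

These orders carry all but $o(e^X/X)$ closed geodesics of length at most $X$. Indeed, there are $O(n\log^2n)$ geodesics of trace $n$, and $n^2-4$ has a square factor exceeding $X^{16}$ for only $O(e^{X/2}X^{-4})$ integers $n\le2e^{X/2}$.
\end{remark}

\section{Non-vanishing of central values of $L$-functions}\label{sec:L}
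\begin{proof}[Proof of Corollary \ref{cor:L}]
(i) We argue as in \cite{MV2}. By Theorem \ref{thm:clt} and the argument used for Theorem \ref{thm:main}, we have $V_D\ge1$ once $c$ is small and $D$ is large. The sum in \eqref{eq:popa} vanishes when $\chi(J)=-\epsilon(f)$. So Parseval's identity and Siegel's theorem give
\[
\sum_{\chi(J)=\epsilon(f)}L(f\otimes\theta_\chi,1/2)=c_f^+D^{-1/2}h^2V_D\ge D^{1/2-o(1)}.
\]
By the subconvexity bounds of \cite{HM,MV3}, each term is $O_f(D^{1/2-2\delta_0})$ for an absolute $\delta_0>0$. Hence at least $D^{\delta_0}$ terms are non-zero.

(ii) If $\epsilon_D\le X$, then $D\le4X^2$. Discard the discriminants $D\le X^\varepsilon$ and those failing $(\mathrm S_B)$ with $B=2+5/\varepsilon$. By Lemma \ref{lem:split} there are $O(X^\varepsilon)$ of them. The others have $\ell\le(2/\varepsilon)\log D$, so (i) applies when $X$ is large.
\end{proof}

\begin{thebibliography}{99}\small
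\bibitem{BDL} S. Bettin, S. Drappeau, J. Lee, \emph{Central values of additive twists of automorphic $L$-series}, arXiv:2610.42008.
\bibitem{BjG} M. Bj\"orklund, A. Gorodnik, \emph{Central limit theorems for group actions which are exponentially mixing of all orders}, J. Anal. Math. 141 (2020).
\bibitem{BBK} V. Blomer, F. Brumley, I. Khayutin, \emph{The mixing conjecture under GRH}, arXiv:2212.06280.
\bibitem{BBR} V. Blomer, F. Brumley, M. Radziwi{\l}{\l}, \emph{Joint Linnik problems}, arXiv:2603.05609.
\bibitem{BoG} J. Bourgain, A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008).
\bibitem{CN} P. Constantinescu, A. C. Nordentoft, \emph{Non-vanishing of geodesic periods of automorphic forms}, Geom. Funct. Anal. 35 (2025), 1108--1146.
\bibitem{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
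\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012).
\bibitem{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
\bibitem{HM} G. Harcos, Ph. Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. 163 (2006).
\bibitem{Kh1} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).
\bibitem{Kh2} I. Khayutin, \emph{Non-vanishing of class group $L$-functions for number fields with a small regulator}, arXiv:1901.06710.
\bibitem{Kim} K.-S. Kim, \emph{Mixing of ring class packets on quaternionic quotients}, arXiv:2612.43346.
\bibitem{MV1} Ph. Michel, A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu. Linnik}, Proc. ICM 2006, Vol. II.
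\bibitem{MV2} Ph. Michel, A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. 7 (2007).
\bibitem{MV3} Ph. Michel, A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Ne} A. Nevo, \emph{Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).
\bibitem{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 30 September 2026, github.com/openai/math.
\bibitem{Po} A. Popa, \emph{Central values of Rankin $L$-series over real quadratic fields}, Compos. Math. 142 (2006).
\bibitem{Ri} K. Ribet, \emph{Galois action on division points of Abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).
\bibitem{Va} P. Varj\'u, \emph{Expansion in $\SL_d(\OO_K/I)$, $I$ square-free}, J. Eur. Math. Soc. 14 (2012); arXiv:1001.3664.
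\end{thebibliography}
\end{document}
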